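\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\git}{\mathbin{/\mkern-6mu/}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
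\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Local systems for nonorientable surfaces and arbitrary words]{Global geometry on moduli of local systems for nonorientable surfaces and arbitrary words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the relative character varieties of a compact surface of Euler characteristic at most $-2$, orientable or not, have log canonical log Calabi-Yau compactifications, for every connected reductive group and all boundary invariants. We also prove a converse: in a free group of rank at least three, all level sets of the $\SL_2$-trace of a word are log Calabi-Yau if and only if the word is the boundary of a surface. Both results come from a construction of logarithmic forms out of Whitehead graphs.
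\end{abstract}

\maketitle

\section{Introduction} \label{sect:1}

\subsection{Main results}
Let $S$ be a compact connected surface with $n\geq0$ boundary circles, each given a direction. Let $G$ be a connected complex reductive group. For $k\in(G\git G)^n$, let
$$X_{S,k}\subset\Hom(\pi_1S,G)\git G$$
be the reduced locus where the boundary monodromies have conjugation invariants $k$. We call an irreducible variety $X$ \emph{log Calabi-Yau} if $X=Z\setminus D$ for a normal projective variety $Z$ and a reduced divisor $D$ such that $K_Z+D\sim0$ and $(Z,D)$ is log canonical.

For $G=\SL_2$ and $S$ orientable with nonempty boundary, Whang \cite{whang} constructed a normal compactification of $X_{S,k}$ with $K_Z+D\sim0$. Later work, recalled in Section \ref{sect:1.4}, obtained log canonical singularities and treated other groups, for orientable surfaces. Our first result is that orientability, and with it the symplectic structure, is not needed.

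\begin{theorem}\label{main}
Let $S$ be a compact connected surface with $\chi(S)\leq-2$, orientable or not, with or without boundary. For every $G$ and $k$, each connected component of $X_{S,k}$ has Gorenstein canonical singularities and is log Calabi-Yau. If $G$ is semisimple and simply connected, then $X_{S,k}$ is irreducible.
\end{theorem}

For nonorientable surfaces the bound is sharp: each of the three with $\chi(S)=-1$ has a nonnormal $X_{S,k}$ (Section \ref{sect:1.3}).

Next we replace the boundary circles by arbitrary words. Let $G\neq1$ be semisimple and simply connected, with fundamental characters $\ch_1,\dots,\ch_r$. Let $F$ be free on $a_1,\dots,a_m$ with $m\geq2$, and put $X=\Hom(F,G)\git G$. Given a tuple $\w=(w_1,\dots,w_n)$ of nontrivial elements of $F$, list the $N=nr$ functions $\rho\mapsto\ch_i\rho(w_j)$ as $f=(f_1,\dots,f_N)$. For $k\in\C^N$ put
$$X_{\w,k}=f^{-1}(k),\qquad X^\circ_{\w,k}=X\setminus\textstyle\bigcup_i\{f_i=k_i\}.$$
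We say that $\w$ \emph{bounds a surface} if $F$ can be identified with the fundamental group of a compact surface whose boundary circles are $w_1,\dots,w_n$. For one word, this means that it is carried by an automorphism of $F$ to $[a_1,a_2]\dotsm[a_{m-1},a_m]$ or to $a_1^2\dotsm a_m^2$.

\begin{theorem}\label{converse}
We have the following.
\begin{enumerate}
\item[\textup{(1)}] Let $G=\SL_2$ and $m\geq3$. All level sets $X_{w,k}$ of the trace of a word $w$ are log Calabi-Yau if and only if $w$ bounds a surface.
\item[\textup{(2)}] For any $G$ and $\w$ as above, $X^\circ_{\w,k}$ is log Calabi-Yau for general $k$ if and only if $\w$ bounds a surface.
\end{enumerate}
\end{theorem}

One part of the log Calabi-Yau property holds far more widely. Call $\w$ \emph{separable} if there is a nontrivial free decomposition $F=F'*F''$ with each $w_j$ conjugate into a factor.

\begin{theorem}\label{nonvanishing}
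Let $Y$ be a component of a general nonempty fiber of $f$. If $\w$ is separable, then $Y$ is generically covered by images of $\A^1$. Otherwise $Y$ has positive logarithmic geometric genus. Thus $Y$ has nonnegative logarithmic Kodaira dimension exactly when $\w$ is not separable.
\end{theorem}

\subsection{Outline of proofs}
In Section \ref{sect:2}, a word filtration degenerates $X$ to a space of configurations of $2m$ decorated flags. The leading term of $\prod f_i$ depends only on the Whitehead graph of $\w$. For the boundary of a surface this graph is a cycle, whether or not the surface is orientable.

In Section \ref{sect:3}, we attach a logarithmic form on the degenerate space to every $2$-connected graph, and lift it to $X$ by a vanishing theorem. The numerator of the lift is constant exactly when the graph is a cycle. This gives Theorem \ref{nonvanishing} and, granting Theorem \ref{main}, Theorem \ref{converse}.

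In Section \ref{sect:4}, adjunction turns the form of a cycle into a compactification of $X_{S,k}$. In Section \ref{sect:5}, we cut $S$ along a curve to show that $X_{S,k}$ has no log canonical centers. Section \ref{sect:6} treats closed surfaces and reductive groups, using the minimal model program.

\subsection{Example} \label{sect:1.3}
Let $G=\SL_2$ and $F=\langle a,b\rangle$. Then $X=\A^3$ with coordinates $x=\tr a$, $y=\tr b$, $z=\tr ab$. Each level set of a function $f$ carries the form $\Omega_k=dx\,dy\,dz/df$. For the one holed Klein bottle,
$$\tr(a^2b^2)=xyz-x^2-y^2+2,\qquad\Omega_k=\frac{dx\,dy}{xy}.$$
The level sets with $k\neq2$ are log Calabi-Yau, while that with $k=2$ is singular along a line. The word $a^2b^3$ bounds no surface, and
$$\tr(a^2b^3)=x(y^2-1)z-x^2y-y^3+3y,\qquad\Omega_k=\frac{dx\,dy}{x(y^2-1)}.$$
Here both $\Omega_k$ and $y\Omega_k$ are logarithmic, so the general level set is not log Calabi-Yau.

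The two holed projective plane has boundary words $b$ and $a^2b$. Its variety $X_{S,k}$ is the conic $xz=k_1+k_2$, which can be reducible. For the closed surface with $\chi=-1$, consider the equation $a^2b^2c^2=-1$ in $\SL_2$. The traceless triples form an irreducible component. It meets, without containing, a connected family of diagonal solutions. So the $\PGL_2$-character variety of this surface is not normal.

\subsection{Remarks} \label{sect:1.4}
For orientable surfaces, the log Calabi-Yau property is a folklore conjecture; see \cite[Conjecture 1.1]{ab}. Arg\"uz and Bousseau \cite{ab} proved it for $\SL_2$, including closed surfaces. Kim \cite{kim} treated $\SL_3$ on punctured surfaces, and Mauri, Mazzon and Stevenson \cite{mms} the closed torus in type A, with $K_Z+D\sim_\Q0$. Su \cite{su} proved it for reductive groups on punctured surfaces with generic boundary invariants, and for all invariants in type A. He also treats closures of nonregular conjugacy classes, which we do not. The point of Theorem \ref{main} is the nonorientable case. We know of no earlier result on that case, or on Theorems \ref{converse} and \ref{nonvanishing}. A different characterization of surface words, by word measures on families of compact groups, is due to Magee and Puder \cite{mp}.

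Our filtration extends Whang's word filtration. Degenerations of this kind were studied by Manon \cite{manon}. The passage from a degeneration to log canonicity by inversion of adjunction follows \cite{ab} and \cite{su}, and the observation that the boundary visits each corner once is central to \cite{su}. The form attached to a cycle is the cluster volume form of Fock and Goncharov \cite{fg}. The gluing formula of Section \ref{sect:5} is an algebraic version of Witten's \cite{witten}, and the counting argument in Section \ref{sect:6} is modeled on Aizenbud and Avni \cite{aa}. Theorem \ref{boundary} shows in passing that Whang's own compactification is log canonical, a point left open in \cite{ab}.

Our converse for fibers has two limits. It concerns one word and $\SL_2$, and its proof uses the irreducibility of the special level sets. We have not decided whether a word whose general level set is log Calabi-Yau must bound a surface.

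\subsection{Conventions} \label{sect:1.5}
We work over $\C$. Let $K$ be the function field of a variety. A \emph{form} on $K$ is a nonzero rational differential form of top degree. Equalities of forms and of leading terms are understood up to nonzero constants. A \emph{volume form} on a normal variety is a form without zeros or poles. Haar forms are written $dg$, $dt$, $d\tau$.

A \emph{valuation} of $K$ is either trivial or of the form $v=c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a normal model. For a form $\eta$, put $A_\eta(v)=c(1+\ord_E\eta)$, and $A_\eta(v)=0$ if $v$ is trivial. We call $\eta$ \emph{logarithmic} if $A_\eta\geq0$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] $A_{\phi\eta}(v)=A_\eta(v)+v(\phi)$. If $v$ is a valuation of a finite extension of $K$, then $A_\eta(v)=A_\eta(v|_K)$.
\item[(F2)] If $T$ is a torus and $v$ a valuation of $K(T)$, then $A_{\eta\wedge dt}(v)\geq A_\eta(v|_K)$. Equality holds if $v$ is $T$-invariant, that is, monomial. For $K=\C$ it holds only then.
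\item[(F3)] A form with simple poles along a normal crossing divisor on a smooth projective variety is logarithmic. Exterior products of logarithmic forms are logarithmic.
\item[(F4)] Let $Z$ be the $\Proj$ of a normal graded domain containing an element $s\neq0$ of degree one. By (F2), $\eta$ has a simple pole along a prime divisor of $Z$ if and only if $\eta\wedge ds/s$ has one along its cone.
\end{enumerate}
The logarithmic geometric genus $\bar p_g(Y)$ is the dimension of the space of logarithmic forms that are regular on a resolution of $Y$. If $Y=Z\setminus D$ is log Calabi-Yau and $\eta$ is logarithmic without poles on $Y$, then $\Div\eta+D$ is effective and linearly trivial. So $\eta$ is a volume form on $Y$, and it is unique.

A variety with rational singularities and a volume form is Gorenstein and canonical. Rational singularities pass to reductive quotients \cite{boutot}. Until Section \ref{sect:6.3}, $G$ is semisimple and simply connected of rank $r\geq1$, and $\ch=(\ch_1,\dots,\ch_r):G\to\A^r$.

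\section{Word compactifications} \label{sect:2}

In this section we construct the degeneration of $X$. Section \ref{sect:2.1} concerns volume forms on quotients. Section \ref{sect:2.2} finds the canonical module of the Rees algebra, and Section \ref{sect:2.3} computes leading terms.

\subsection{Quotient forms} \label{sect:2.1}
Let a connected reductive group $H$ act on a normal affine variety $P$, with finite generic stabilizers and $\dim P\git H=\dim P-\dim H$. The field $\C(P\git H)$ is algebraically closed in $\C(P)$, so it equals $\C(P)^H$. An invariant form $\mu$ on $P$ therefore gives a form $\mu/H$ on $P\git H$, by contraction with a basis of the Lie algebra. The next lemma is a case of a theorem of Knop \cite{knop}.

\begin{lemma}\label{quotient}
If $\mu$ is a volume form and stabilizers are finite outside a subset of codimension two, then $\mu/H$ is a volume form.
\end{lemma}

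\begin{proof}
A prime divisor $E\subset P\git H$ is dominated by an invariant prime divisor $E'\subset P$. Take a smooth slice transverse to the orbit at a general point of $E'$. It is generically finite over $P\git H$, and $\mu/H$ pulls back to a volume form on it. By (F1), $1=eA_{\mu/H}(\ord_E)$ for a positive integer $e$. Both factors are integers, so $\ord_E(\mu/H)=0$.
\end{proof}

\begin{lemma}\label{pairs}
The pairs in $G^2$ with infinite centralizer have codimension at least $2$, and at least $2r$ if $G$ is simple.
\end{lemma}

\begin{proof}
Such a pair lies in the centralizer $H$ of a nonzero semisimple or nilpotent element of the Lie algebra. These subgroups fall into finitely many conjugacy classes, and the conjugates of $H^2$ sweep out a set of codimension at least $\dim G/H$. A nonzero adjoint orbit has dimension at least $2$, and at least $2r$ if $G$ is simple.
\end{proof}

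Hence the Haar form of $G^m$ gives a volume form $\Omega$ on $X$, and $X$ has canonical singularities. The ring $R=\C[X]$ is factorial with constant units, since $\C[G^m]$ is so and $G$ is connected without characters. In particular $\Omega$ does not depend on the basis of $F$.

\subsection{The Rees algebra} \label{sect:2.2}
Fix a Borel subgroup $B=TU$ and let $\Acal=G/U$. Let $\delta$ be the sum of the fundamental weights. For a dominant weight $\lambda$, let $V_\lambda$ be the simple module and $V_{\lambda^*}$ its dual. Let $|\lambda|$ be the pairing of $\lambda$ with the sum of the positive coroots. A point $\xi\in\Acal$ determines vectors $\xi^\lambda\in V_\lambda$, by translating fixed highest weight vectors. Put
$$[\xi,\xi']_\lambda=\langle\xi^\lambda,\xi'^{\lambda^*}\rangle,\qquad[\xi,\xi']=[\xi,\xi']_\delta.$$
These functions are multiplicative in $\lambda$, and $[\xi,\xi']=\pm[\xi',\xi]$. The $G$-invariant volume form $d\xi$ on $\Acal$ has the same weight under right translation by $T$ as $[\xi,\xi']^2$.

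Filter $\C[G]$ by giving the matrix coefficients of $V_\lambda$ degree $|\lambda|$. We recall from \cite{popov} that $\Spec\C[\Acal]$ has rational singularities, that the complement of $\Acal$ in it has codimension at least two, and that
$$\Gr\C[G]=\bigoplus_\lambda V_\lambda^*\otimes V_{\lambda^*}^*=\C[\Acal\times\Acal]^T.$$
Here the leading term of the matrix of $g$ on $V_\lambda$ is the rank one operator $\xi^\lambda\otimes\xi'^{\lambda^*}$. Transposing shows that the leading term for $g^{-1}$ is $\xi'^\lambda\otimes\xi^{\lambda^*}$.

A basis of $F$ now gives a filtration of $R=\C[G^m]^G$. For $\SL_2$ it is the word filtration of \cite{whang}. Let $I$ be the set of the $2m$ letters $a_i^{\pm1}$, and write points of $\Acal^I$ as $(\xi_x)_{x\in I}$. Put
$$\Rcal=\bigoplus_{j\geq0}(\Fil_jR)s^j,\qquad R_0=\Rcal/(s)=\C[\Acal^I]^{G\times T^m},$$
and let $\Xcal\supset X_0$ be their spectra. We write $\phi^0\in R_0$ for the leading term of $\phi\in R$, and $[x,y]$ for $[\xi_x,\xi_y]$. The grading of $R_0$ comes from giving $\xi_x^\lambda$ degree $|\lambda|/2$, so $[x,y]$ and $d\xi_x$ both have degree $|\delta|$.

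\begin{proposition}\label{rees}
Let $\alpha=2m|\delta|$. The variety $X_0$ has canonical singularities, with volume form $\Omega_0=(\bigwedge_xd\xi_x)/(G\times T^m)$ of degree $\alpha$. The variety $\Xcal$ is normal and Gorenstein, with volume form $\widetilde\Omega=s^\alpha ds\wedge\Omega$. The residue of $\widetilde\Omega/s$ is $\Omega_0$.
\end{proposition}

\begin{proof}
We have $\dim X_0=\dim X=\dim\Acal^I-\dim(G\times T^m)$. The stabilizer of a point of $\Acal^I$ embeds in the stabilizer in $G$ of its image in $(G/B)^I$. A general triple of flags has finite stabilizer. Every prime divisor of $(G/B)^I$ dominates some product of three factors. Otherwise it would be pulled back from each such product, which is impossible as $|I|\geq4$. So Lemma \ref{quotient} gives the first claim.

It follows that $\Rcal$ is normal and Gorenstein, with a homogeneous volume form of degree $\alpha+1$ inducing $\Omega_0$. On $\Xcal\setminus X_0=X\times\G_m$, the only volume form of that degree is $s^\alpha ds\wedge\Omega$.
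\end{proof}

\subsection{Whitehead graphs} \label{sect:2.3}
Conjugate each word of $\w$ to a cyclically reduced word $x_1\dotsm x_l$, and let $\ell$ be the sum of the lengths. The \emph{Whitehead graph} $\Gamma$ has vertex set $I$ and $\ell$ edges. There is one edge from $x_p^{-1}$ to $x_{p+1}$ for each word and each $p$ modulo $l$.

Multiplying rank one operators, we see that the trace of $x_1\dotsm x_l$ on $V_\lambda$ has degree $l|\lambda|$ and leading term $\prod_p[x_{p+1},x_p^{-1}]_\lambda$. This is nonzero because the word is cyclically reduced. Writing $d_i=\deg f_i>0$, we obtain
\begin{equation}\label{symbol}
\prod_{i=1}^Nf_i^0=\prod_{\text{edges }xy\text{ of }\Gamma}[x,y],\qquad\sum_{i=1}^Nd_i=\ell|\delta|.
\end{equation}

\begin{fact}\label{whitehead}
We have the following.
\begin{enumerate}
\item[\textup{(1)}] If $\w$ is not separable and the basis minimizes $\ell$, then $\Gamma$ is $2$-connected, that is, connected and without cut vertices.
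\item[\textup{(2)}] $\w$ bounds a surface if and only if $\Gamma$ is a cycle of length $2m$ for some basis.
\end{enumerate}
\end{fact}

Part (1) is Whitehead's lemma; see \cite{stallings}. For (2), present a surface as a disk with $m$ bands, possibly twisted. The edges of $\Gamma$ are then the arcs of the boundary of the disk between consecutive band ends. Conversely, if $\Gamma$ is a cycle, the mapping cylinder of $\w$ over the rose with $m$ petals is a surface.

\section{Logarithmic forms} \label{sect:3}

In Section \ref{sect:3.1} we construct a logarithmic form on $X_0$, and in Section \ref{sect:3.2} we lift it to $X$. We deduce Theorems \ref{converse} and \ref{nonvanishing} in Section \ref{sect:3.3}.

\subsection{Ear decompositions} \label{sect:3.1}

\begin{proposition}\label{ears}
If $\Gamma$ is $2$-connected, there is a nonzero $h_0\in R_0$ of degree $(\ell-2m)|\delta|$ such that $h_0\Omega_0/\prod f_i^0$ is logarithmic.
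\end{proposition}

\begin{proof}
Fix $\xi_0,\xi_\infty\in\Acal$ over opposite flags. The map $(g,t)\mapsto(g\xi_0,g\xi_\infty t)$ is an open immersion $G\times T\to\Acal^2$. By invariance, it pulls $d\xi\wedge d\xi'/[\xi,\xi']^2$ back to $dg\wedge dt$. Next consider the form
$$\theta=\frac{d\xi}{[\xi_0,\xi][\xi,\xi_\infty]}$$
on $\Acal$. It is right $T$-invariant. The induced form on $G/B$ has as polar divisor the sum of the Schubert divisors and the opposite Schubert divisors. This pair is log canonical \cite{ks}, so $\theta$ is logarithmic.

We build a form on $\Acal^I$ one vertex at a time. Start with an edge $x_0y_0$ and the form $d\xi_{x_0}\wedge d\xi_{y_0}/[x_0,y_0]^2$. To attach a new vertex $z$ to two distinct old vertices $x,y$, multiply by
$$\frac{[x,y]\,d\xi_z}{[x,z][z,y]}.$$
If $(\xi_x,\xi_y)=(g\xi_0,g\xi_\infty t)$, the substitution $\xi_z=g\xi$ turns this factor into $\theta$. So any form $\mu$ built this way is invariant under $G\times T^I$, and $\mu/G$ is birationally $dt\wedge\theta\wedge\dots\wedge\theta$. By (F3) and (F2), $\mu/(G\times T^m)$ is logarithmic.

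A $2$-connected graph is obtained from an edge by adding ears. These are paths $x=z_0,z_1,\dots,z_l=y$ with distinct old endpoints and new interior vertices. For each ear, attach $z_p$ to $z_{p-1},y$ for $p=1,\dots,l-1$. The brackets telescope to
$$[x,y]\Big/\prod_{p=1}^l[z_{p-1},z_p].$$
The first ear has endpoints $x_0,y_0$, and there are $\ell-2m$ further ears. Let $h_0$ be the product of the brackets of their endpoints. By \eqref{symbol}, $\mu=h_0\bigwedge d\xi_x/\prod f_i^0$. As $\mu$ is invariant, $h_0$ lies in $R_0$.
\end{proof}

\subsection{Lifting} \label{sect:3.2}

\begin{proposition}\label{lift}
If $\Gamma$ is $2$-connected, there is a nonzero $h\in R$ of degree exactly $(\ell-2m)|\delta|$ such that every valuation $v$ of $\C(X)$ satisfies
\begin{equation}\label{ineq}
A_{h\Omega}(v)\geq\sum_{i=1}^N\min(v(f_i),0).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathfrak a=\prod_i(f_is^{d_i},s^{d_i})\subset\Rcal$. Its restriction to $X_0$ is generated by $\prod f_i^0$. Take a $\G_m$-equivariant log resolution $\Ycal\to\Xcal$ of $X_0$ and $\mathfrak a$. Let $Y_0$ be the strict transform of $X_0$. Write $\mathfrak a\Ocal_\Ycal=\Ocal_\Ycal(-M)$ and
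$$M'=M-M_{\mathrm{red}}=\lfloor(1-\varepsilon)M\rfloor$$
for small $\varepsilon>0$. Since $\Xcal$ is affine and $-M$ is nef over it, Kawamata-Viehweg vanishing gives $H^1(\Ycal,\omega_\Ycal(-M'))=0$. Hence the residue map
$$H^0(\Ycal,\omega_\Ycal(Y_0-M'))\to H^0(Y_0,\omega_{Y_0}(-M'))$$
is surjective.

Let $h_0$ be as in Proposition \ref{ears}. The form $h_0\Omega_0$ is regular on $Y_0$, because $X_0$ is canonical. It vanishes along $M'|_{Y_0}$, because $h_0\Omega_0/\prod f_i^0$ is logarithmic. So it has a lift, which we may take homogeneous. On $\Xcal$ the lift has only a simple pole along $X_0$. It therefore equals
$$hs^{\deg h_0}\,\widetilde\Omega/s=s^{\ell|\delta|}\,h\Omega\wedge ds/s$$
for some $h\in R$ with leading term $h_0$. This form is a section of $\omega_\Ycal(Y_0+M_{\mathrm{red}})(-M)$, and $Y_0+M_{\mathrm{red}}$ has normal crossings. So its value of $A$ is at least $\tilde v(\mathfrak a)$ for every valuation $\tilde v$ centered on $\Xcal$.

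Given $v$, let $\tilde v$ be the monomial extension to $\C(X)(s)$ with $\tilde v(s)=\sigma$. It is centered on $\Xcal$ for $\sigma\gg0$. By (F2) we get
$$\ell|\delta|\sigma+A_{h\Omega}(v)\geq\sum_i\big(d_i\sigma+\min(v(f_i),0)\big),$$
and the terms in $\sigma$ cancel by \eqref{symbol}.
\end{proof}

\subsection{Proofs of Theorems \ref{converse} and \ref{nonvanishing}} \label{sect:3.3}
Fix a smooth projective compactification $\overline X$ of a resolution of $X$, with normal crossing boundary, on which each $f_i$ is a morphism to $\P^1$.

\begin{proof}[Proof of Theorem \ref{nonvanishing}]
Suppose that $\w$ is separable, with $F=F'*F''$. Conjugating $\rho|_{F''}$ while fixing $\rho|_{F'}$ preserves $f$. It does not preserve all functions on $X$, and $G$ is generated by unipotent one-parameter subgroups. So one of these subgroups moves a general point of $X$ along a nonconstant image of $\A^1$ inside a fiber.

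Otherwise, choose a basis as in Fact \ref{whitehead}(1), and take $h$ from Proposition \ref{lift}. The form $h\Omega$ is regular on the resolution of $X$. If a boundary component $E\subset\overline X$ dominates the image of $f$, then $\ord_Ef_i\geq0$ for all $i$. By \eqref{ineq}, $h\Omega$ has at most a simple pole along $E$. Dividing $h\Omega$ by a form on the image of $f$, we get a nonzero form on each component of a general fiber in $\overline X$, with at most simple poles along the boundary.
\end{proof}

A log Calabi-Yau variety with canonical singularities has $\bar p_g=1$, so it is not generically covered by images of $\A^1$.

\begin{proof}[Proof of Theorem \ref{converse}(2)]
Suppose first that $\Gamma$ is $2$-connected, and let $k$ be general. The divisors $\{f_i=k_i\}$ of $\overline X$ have normal crossings with each other and with the boundary. Along each boundary component, $\ord(f_i-k_i)=\min(\ord f_i,0)$. So by \eqref{ineq}, the form
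$$\eta_k=\frac{h\Omega}{\prod_i(f_i-k_i)}$$
is logarithmic.

Assume that $X^\circ_{\w,k}$ is log Calabi-Yau for general $k$. Then $\w$ is not separable, so we may take $\Gamma$ to be $2$-connected. Then $\eta_k$ is a volume form on $X^\circ_{\w,k}$, so $h$ has no zeros there. But $h$ does not depend on $k$, and each point of $X$ lies in $X^\circ_{\w,k}$ for general $k$. Thus $h$ is constant, and $\ell=2m$. A $2$-connected graph with $2m$ vertices and $2m$ edges is a cycle, so $\w$ bounds a surface.

Conversely, if $\Gamma$ is a cycle then $h=1$, and
$$\eta_k\wedge\frac{ds}{s}=\frac{\widetilde\Omega}{s\prod_i(f_i-k_i)s^{d_i}}.$$
This form is logarithmic, and its poles are exactly the zeros of the denominator. By (F4), $\Proj\Rcal$ is the required compactification.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}(1)]
Sufficiency is a case of Theorem \ref{main}, proved below, since $1-m\leq-2$. Suppose that all level sets of $f=\tr w$ are log Calabi-Yau. The general one has canonical singularities by Bertini's theorem, so $w$ is not separable. Take $h$ from Proposition \ref{lift}; then $\deg h=\ell-2m<\ell=\deg f$.

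For general $k$, the form $h\Omega/df$ on $X_{w,k}$ is logarithmic without poles, so it is a volume form. Since $\Omega/df$ is also a volume form, $h$ does not vanish on $X_{w,k}$. Hence each component of $\{h=0\}$ lies in a level set $\{f=c\}$. It is the whole level set, as the latter is irreducible. Now $f-c$ is a power of a prime element of $R$, and the exponent is one because the other level sets are irreducible too. So $f-c$ would divide $h$. This is impossible by degree, $R_0$ being a domain. Thus $h$ is constant, and $\Gamma$ is a cycle as before.
\end{proof}

\section{Surfaces with boundary} \label{sect:4}

In this section $S$ has nonempty boundary and $\chi(S)=1-m\leq-1$. We take $\w$ to be its boundary and choose a basis for which $\Gamma$ is a cycle, so that $\sum d_i=\alpha$. Let $X_k$ be the scheme-theoretic fiber $f^{-1}(k)$, and let $\Omega_k=\Omega/df_1\dotsm df_N$. We compactify $X_k$ in Section \ref{sect:4.1}, and let $k$ vary in Section \ref{sect:4.2}.

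\subsection{The compactification} \label{sect:4.1}
We write slc for semi-log canonical. We use adjunction and its inversion in the following form; see \cite{kawakita} and \cite[Chapter 2]{kollar}.

\begin{fact}\label{adjunction}
Let $H$ and $\Delta$ be effective Cartier divisors on a Gorenstein scheme $Y$ of finite type. Then $(Y,H+\Delta)$ is slc near $H$ if and only if $H$ and $\Delta$ have no common component and $(H,\Delta|_H)$ is slc.
\end{fact}

\begin{proposition}\label{flat}
The map $\Phi=(s,f_1s^{d_1},\dots,f_Ns^{d_N}):\Xcal\to\A^{1+N}$ is flat with Gorenstein fibers, and $C_0=\Phi^{-1}(0)$ is slc. The relative dualizing sheaf has a generator which equals $\Omega_k$ where $s\neq0$.
\end{proposition}

\begin{proof}
Proposition \ref{ears} holds with $h_0=1$. With Proposition \ref{rees}, it shows that the pair $(X_0,\sum\Div f_i^0)$ is log canonical. Applying Fact \ref{adjunction} repeatedly, we find that the $f_i^0$ form a regular sequence and that $C_0$ is slc. A homogeneous regular sequence of positive degrees defines a flat map. The generator is $\widetilde\Omega/d\Phi$, and $d\Phi=s^\alpha ds\wedge df_1\wedge\dots\wedge df_N$.
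\end{proof}

\begin{theorem}\label{boundary}
Every $X_k$ is nonempty, Gorenstein, slc and connected in codimension one. If $X_k$ is normal, then it is irreducible and log Calabi-Yau, with logarithmic volume form $\Omega_k$.
\end{theorem}

\begin{proof}
Let $C\to\A^1$ be the pullback of $\Phi$ along $s\mapsto(s,k_1s^{d_1},\dots,k_Ns^{d_N})$. Then $C$ is a Gorenstein cone containing $C_0$ as a Cartier divisor, with complement $X_k\times\G_m$. By Fact \ref{adjunction}, $(C,C_0)$ is slc near $C_0$. It is then slc everywhere, by the contracting $\G_m$-action.

Being connected and Cohen-Macaulay, $C$ is connected in codimension one. It is smooth at the generic points of the reduced divisor $C_0$. This proves the first claim, and shows that $C$ is normal and irreducible if $X_k$ is normal.

In that case let $Z=\Proj\C[C]$ and $D=\{s=0\}$. The form $\Omega_k\wedge ds/s$ has divisor $-C_0$, so $\Div\Omega_k=-D$ by (F4). Every valuation of $\C(X_k)$ has a monomial extension centered on $C$. As $(C,C_0)$ is log canonical, $\Omega_k$ is logarithmic by (F2).
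\end{proof}

\subsection{Varying the boundary invariants} \label{sect:4.2}

\begin{lemma}\label{relative}
Let $K$ be a function field, $\beta$ a form on $K$, and $k\in K^N$. Suppose that the $K$-variety $X_k$ is geometrically integral, with function field $L$. Then
$$A_{\Omega_k\wedge\beta}(v)\geq A_\beta(v|_K)$$
for every valuation $v$ of $L$. Every valuation of $K$ has an extension for which equality holds.
\end{lemma}

\begin{proof}
Fix a valuation $v_0$ of $K$. Choose a smooth affine model $Q$ of $K$ on which $v_0$ is a multiple of the order along a smooth prime divisor $E=\Div p$. If $v_0$ is trivial, take $p=1$ and $E=\emptyset$. Multiplying $\beta$ by a power of $p$ changes both sides equally. After shrinking $Q$, we may therefore assume that $\Div\beta=-E$ and that $k$ is regular outside $E$. Then $A_\beta(v_0)=0$.

Let $u$ be a coordinate on $\A^1$ and put $\sigma=up^e$ with $e\gg0$. Then
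$$(\sigma,k_1\sigma^{d_1},\dots,k_N\sigma^{d_N}):Q\times\A^1\to\A^{1+N}$$
is a morphism. Let $\Ccal$ be the pullback of $\Phi$ along it. This is an affine variety with function field $L(u)$. Its coordinate ring is nonnegatively graded, with $\deg u=1$ and with $\C[Q]$ in degree zero. We have $\{u=0\}=Q\times C_0$. As in the previous proof, $(\Ccal,\Div(up))$ is slc. Its log canonical sheaf is generated by $\Omega_k\wedge\beta\wedge du/u$.

If $v$ extends $v_0$, its monomial extension with $v(u)\gg0$ is centered on $\Ccal$. The inequality follows from (F2). For the last claim we may assume $E\neq\emptyset$. A component of $\{p=0\}\subset\Ccal$ is $\G_m$-invariant, dominates $E$ by flatness, and is a simple pole of the above form. By (F2) it gives the required extension, after rescaling.
\end{proof}

\section{Analysis of singularities} \label{sect:5}

From now on $\chi(S)\leq-2$, and $S$ may be closed. In Section \ref{sect:5.1} we cut $S$ into two pieces, and in Section \ref{sect:5.2} we express the volume form through those of the pieces. Section \ref{sect:5.3} completes the case of nonempty boundary.

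\subsection{Cutting along a curve} \label{sect:5.1}
If $S$ is orientable of positive genus, or has at least three crosscaps, it contains a one holed torus $S_1$. Otherwise it has at least two boundary circles, and we let $S_1$ be a pair of pants containing two of them. In either case $S=S_1\cup_\gamma S_2$ for a separating curve $\gamma$, and $\chi(S_i)\leq-1$.

The group $\pi_1S_i$ is free on its handle or crosscap generators together with its boundary loops other than $\gamma$. Let $P_i$ be the variety of its representations with the prescribed invariants on these loops. It is a product of at least two factors, each of which is $G$ or a fiber of $\ch$. The fibers of $\ch$ are irreducible complete intersections with rational singularities, and they contain a dense regular conjugacy class \cite{steinberg,hesselink}. The forms $dg$ and $dg/d\ch$ give a volume form $\mu_i$ on $P_i$. A regular element lies in only finitely many parabolic subgroups. Hence a general point of $P_i$ lies in no proper parabolic subgroup, and is stable.

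If $S$ is closed, fix a central element $z\in G$; otherwise put $z=1$. Define $q_i:P_i\to G$ by $q_1(\rho)=\rho(\gamma)$ and $q_2(\rho)=z\rho(\gamma)$. Put
$$\Rep=P_1\times_GP_2,\qquad Y=\Rep\git G,\qquad q=\ch\circ\,q_1:Y\to\A^r.$$
If $S$ has boundary, then $Y=X_k$. If $S$ is closed and $z=1$, then $Y_{\mathrm{red}}=X_{S,k}$.

\begin{lemma}\label{generic}
There is a dense open set $V\subset\A^r$ over which $\Rep$ and $Y$ have rational singularities.
\end{lemma}

\begin{proof}
Let $\rho\in P_1$ be such that $\rho(\gamma)\in T$ is regular. If $\rho$ has infinite centralizer, then it lies in a proper Levi subgroup containing $T$. Fix a nontrivial character of this subgroup. Since $\gamma$ is a commutator or a product of two boundary loops, the character can take only finitely many values on $\rho(\gamma)$. So $\rho$ has finite centralizer whenever $\ch\rho(\gamma)$ lies in a suitable $V$.

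At such a point, the commutator map is smooth if $S_1$ is a torus. If $S_1$ is a pair of pants, then $q_1$ is submersive along the orbit of $G^2$, which acts by conjugating the two factors separately. In both cases $\Rep$ is smooth-locally isomorphic to a product of a smooth variety and fibers of $\ch$.
\end{proof}

For $t\in T$ put $P_{i,t}=q_i^{-1}(t)$. If $t$ is regular, then $X_{i,t}=P_{i,t}\git T$ is a fiber of $P_i\git G\to\A^r$. It is thus one of the schemes of Section \ref{sect:4} for $S_i$; let $\Omega_i$ be its form. For general $t$ it is normal, because $P_i\git G$ is. By Theorem \ref{boundary} it is then irreducible and log Calabi-Yau. For general $t$ the stable points are dense in $P_{i,t}$, which is therefore irreducible too. It follows that $Y$ has exactly one component $Y'$ dominating $\A^r$.

\subsection{The gluing formula} \label{sect:5.2}
Let $\mu=\mu_1\wedge\mu_2/dg$ be the residue form on $\Rep$, and let $\Omega_Y=\mu/G$ on $Y'$. If $S$ has boundary, eliminating one boundary generator shows that $\Omega_Y=\Omega_k$.

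Let $L_0$ be the function field of $X_{1,t}\times X_{2,t}$ over the generic point $t$ of $T$. Over a finite extension $L$ of $L_0$, lift the generic point of this product to $(\rho_1,\rho_2)\in P_{1,t}\times P_{2,t}$. Let $\tau$ be the generic point of a second copy of $T$. Then $(\rho_1,\tau\rho_2\tau^{-1})$ exhibits $L(\tau)$ as a finite extension of $\C(Y')$.

\begin{proposition}\label{gluing}
On $L(\tau)$ we have $\Omega_Y=dt\wedge\Omega_1\wedge\Omega_2\wedge d\tau$. Consequently, every valuation $v$ of $L(\tau)$ satisfies
$$A_{\Omega_Y}(v)\geq A_{dt}(v|_{\C(t)})\geq0.$$
\end{proposition}

\begin{proof}
Write $\mu_i=\nu_i\wedge q_i^*dg$, where $\nu_i$ is a form on the fibers of $q_i$. Then $\mu=\nu_1\wedge\nu_2\wedge dg$. Let $\Delta$ be the Weyl denominator. Weyl's formulas give
$$dg=\Delta^2\,dt\wedge d(G/T),\qquad d\ch=\Delta\,dt.$$
Therefore $\Omega_i=(\mu_i/G)/d\ch=\Delta\cdot(\nu_i/T)$. Likewise
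$$\Omega_Y=\Delta^2\,dt\wedge(\nu_1\wedge\nu_2)/T=\Delta^2\,dt\wedge(\nu_1/T)\wedge(\nu_2/T)\wedge d\tau.$$
This is the formula. The inequality follows from (F2), (F1), and two applications of Lemma \ref{relative}.
\end{proof}

\subsection{Log canonical centers} \label{sect:5.3}

\begin{theorem}\label{normal}
If $S$ has boundary and $\chi(S)\leq-2$, then every $X_k$ is irreducible, has canonical singularities, and is log Calabi-Yau.
\end{theorem}

\begin{proof}
Let $v$ be a nontrivial valuation of $\C(Y')$ centered on $Y'$, and suppose that $A_{\Omega_k}(v)=0$. Extend $v$ to $L(\tau)$. By Proposition \ref{gluing} and (F2), its restriction to $\C(t)$ is monomial. This restriction is nonnegative on $\C[\A^r]$, and hence on the integral extension $\C[T]$. So it is trivial, which means that the center of $v$ dominates $\A^r$. The center therefore meets $q^{-1}(V)$. There $X_k$ is Gorenstein with rational singularities, by Lemma \ref{generic}, and so $A_{\Omega_k}(v)>0$. This is a contradiction.

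By Theorem \ref{boundary}, $X_k$ is nodal and connected in codimension one. A divisor of nodes lying on $Y'$ would give a simple pole of $\Omega_k$ on the normalization of $Y'$, which we have just excluded. Hence $X_k=Y'$, and it is normal by Serre's criterion. Its log discrepancies are positive integers, so it is canonical. Theorem \ref{boundary} gives the last claim.
\end{proof}

\section{Closed surfaces and reductive groups} \label{sect:6}

We now complete the proof of Theorem \ref{main}. Section \ref{sect:6.1} gives a criterion for the log Calabi-Yau property. We apply it to closed surfaces in Section \ref{sect:6.2}, and to reductive groups in Section \ref{sect:6.3}.

\subsection{A criterion} \label{sect:6.1}
Given a logarithmic form $\eta$, call a function $\phi$ \emph{bounded} if $v(\phi)\geq0$ whenever $A_\eta(v)=0$.

\begin{lemma}\label{mmp}
Let $Y$ be an affine variety with canonical singularities and a logarithmic volume form $\eta$. Then $Y$ is log Calabi-Yau if and only if every bounded regular function on $Y$ is constant.
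\end{lemma}

\begin{proof}
If $(Z,D)$ is a log Calabi-Yau compactification, then $\Div\eta=-D$, so a bounded regular function extends to $Z$.

Conversely, let $W$ be a log resolution of the projective closure of $Y$ in some affine embedding. Let $H$ be the pullback of the hyperplane at infinity, and $D$ its support. Then $E=\Div\eta+D$ is effective, and it is exceptional over $Y$. A section of $jE$ is a regular function $\phi$ on $Y$ such that $\phi\eta^{\otimes j}$ is a section of $j(K_W+D)$. Hence $v(\phi)+jA_\eta(v)\geq0$ for all $v$, and $\phi$ is bounded. So $h^0(jE)=1$ for all $j\geq0$.

Let $H_1\in|H|$ be general and put $\Theta=D-\varepsilon H+\varepsilon H_1$. For small rational $\varepsilon>0$, the pair $(W,\Theta)$ is klt, $\Theta$ is big, and $K_W+\Theta\sim_\Q E$. By \cite{bchm}, the minimal model program gives a $\Q$-factorial model $W\dashrightarrow W'$ on which the image $E'$ of $E$ is semiample. Only components of $E$ are contracted. Since $h^0(jE')=1$, we have $E'=0$. Thus $\Div\eta=-D'$ on $W'$, and $\Ocal(W'\setminus D')=\C[Y]$.

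The image $H'$ of $H$ is big with support $D'$. For small rational $\varepsilon'>0$, the divisor $\varepsilon'H'$ is $\Q$-linearly equivalent to the log canonical divisor of the klt pair $(W',\Theta'+\varepsilon'H')$. So its section ring is finitely generated \cite{bchm}. Let $Z$ be the $\Proj$ of this ring. It is normal, and $Y$ is the nonvanishing locus of the section $1$. As $W'\dashrightarrow Z$ is a birational contraction, each component of $Z\setminus Y$ comes from $D'$. So $\eta$ has a simple pole along each of them.
\end{proof}

\subsection{Closed surfaces} \label{sect:6.2}
Let $S$ be closed and put $l=2-\chi(S)\geq4$. The problem splits over the simple factors of $G$, so we take $G$ simple. The scheme $\Rep$ of Section \ref{sect:5.1} is given in $G^l$ by the equation $w=z$, where $w$ is the surface word in $l$ letters.

For a finite group $H$, the Frobenius-Schur formula says that the number of solutions in $H^l$ of $w=y$ is
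\begin{equation}\label{frobenius}
|H|^{l-1}\sum_\psi\epsilon_\psi\,\frac{\psi(y)}{\psi(1)^{l-1}}.
\end{equation}
Here $\psi$ runs over the irreducible characters, and $\epsilon_\psi\in\{0,\pm1\}$. We have $\epsilon_\psi=1$ if $\psi$ is trivial or the surface is orientable.

\begin{proposition}\label{closedsing}
The scheme $Y$ is irreducible with canonical singularities, and $\Omega_Y$ is a volume form on it.
\end{proposition}

\begin{proof}
We use two results. First, a local complete intersection variety has rational singularities if and only if all its jet schemes are irreducible \cite{mustata}. Second, for the orientable surface of genus two and $z=1$, the scheme $\Rep$ is an irreducible complete intersection with rational singularities \cite{li,hss}.

Fix $j\geq0$, reduce modulo a large prime, and put $H=G(\F[t]/t^{j+1})$. Let the finite field $\F$ grow. By the two results, formula \eqref{frobenius} in genus two, and the Lang-Weil estimates,
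$$\sum_{\psi\neq1}\psi(1)^{-2}\to0.$$
Since $l\geq4$, formula \eqref{frobenius} now shows that the $j$th jet scheme of our $\Rep$ has $(1+o(1))|H|^{l-1}$ points. Each of its components has at least the expected dimension, so it is irreducible of that dimension. In particular $\Rep$ is an irreducible complete intersection, and it is reduced by Lemma \ref{generic}. Hence $\Rep$ and $Y$ have rational singularities, and $\mu$ is a volume form.

It remains to check the hypothesis on stabilizers in Lemma \ref{quotient}. The group $G(\F)$ has $O(|\F|^r)$ irreducible characters. Apply \eqref{frobenius} to the word in the last $l-2\geq2$ letters. It shows that the fibers of the projection $\Rep\to G^2$ to the first two letters have dimension at most $(l-3)\dim G+r$. By Lemma \ref{pairs}, the points with infinite stabilizer have codimension at least $r$ in $\Rep$. This suffices if $r\geq2$. For $\SL_2$, the subgroups in the proof of Lemma \ref{pairs} have dimension one. So these points form a set of dimension at most $l+2\leq\dim\Rep-3$.
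\end{proof}

\begin{theorem}\label{closed}
The variety $Y$ is log Calabi-Yau.
\end{theorem}

\begin{proof}
The form $\Omega_Y$ is logarithmic by Proposition \ref{gluing}. Let $\phi\in\C[Y]$ be bounded. By (F1) it is bounded on $L(\tau)$. We show that it is constant, one factor of the gluing formula at a time.

First, $\phi$ is a Laurent polynomial in $\tau$ over $L$. Monomial valuations in $\tau$ that are trivial on $L$ have $A_{\Omega_Y}=0$, so $\phi$ does not depend on $\tau$. It therefore descends to a regular function on $X_{1,t}\times X_{2,t}$ for general $t$.

Next, compactify both factors over $\C(t)$ as in Theorem \ref{boundary}. The boundary divisors of the product have $A_{\Omega_Y}=0$, so $\phi$ has no poles along them. Hence $\phi$ is the pullback by $q$ of a rational function on $\A^r$. Each element of $T$ is both a commutator and a square in $G$, so $q$ is surjective. It follows that this rational function is regular, and $\phi\in\C[T]$.

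Finally, by Lemma \ref{relative}, each monomial valuation of $\C(t)$ extends to a valuation with $A_{\Omega_Y}=0$. So $\phi$ is constant, and Lemma \ref{mmp} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}} \label{sect:6.3}
Theorems \ref{normal} and \ref{closed} settle the simply connected semisimple case. In general, write $G=\widetilde G/\Lambda$. Here $\widetilde G$ is the product of a torus and a simply connected semisimple group, and $\Lambda$ is finite and central. Let $l$ be the number of standard generators of $\pi_1S$, so that $l=m$ if $S$ has boundary. We lift these generators to $\widetilde G$.

If $S$ has boundary, the lifts have one of finitely many tuples of boundary invariants. If $S$ is closed, they satisfy $w=z$ for some $z\in\Lambda$. On the torus factor, these conditions define a finite disjoint union of cosets of a subtorus. Hence each connected component of $X_{S,k}$ has the form
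$$(Y\times T')/\Lambda',$$
where $Y$ is as in Theorem \ref{normal} or \ref{closed} (or is a point), $T'$ is a coset of a torus, and $\Lambda'\subset\Lambda^l$ acts by multiplying the generators. The product $Y\times T'$ is log Calabi-Yau with canonical singularities.

We claim that its volume form is $\Lambda'$-invariant. Haar forms are invariant under translations, which proves the claim for closed $S$. If $S$ has boundary, then $\lambda\in\Lambda'$ multiplies $df_1\wedge\dots\wedge df_N$ by $\prod_j\delta(w_j(\lambda))$. Each generator occurs twice in $\w$, and $2\delta$ is trivial on the center. So this factor is $1$.

The form therefore descends to the quotient. As in Lemma \ref{quotient}, (F1) shows that it is a volume form there. By (F1) again, it is logarithmic, the quotient has canonical singularities, and bounded regular functions on the quotient are constant. Lemma \ref{mmp} completes the proof. \qed

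\end{document}
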